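\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Hypothesis}[Lemma]{Hypothesis}
\newtheorem{Remark}[Lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mc}{\mathcal}
\newcommand{\p}{\partial}
\newcommand{\ri}{\mathrm i}
\newcommand{\re}{\mathrm e}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\bp}{\mathbf p}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Hopf bifurcation from Archimedean spiral waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a rigidly rotating Archimedean spiral of a planar reaction-diffusion system bifurcates to meandering spirals when a pair of eigenvalues crosses the imaginary axis. The essential spectrum touches this axis at infinitely many points, which the harmonics of the Hopf frequency approach or hit. We nevertheless obtain a locally unique branch, its direction, and its shape at infinity, with no Diophantine condition. The proof uses Fredholm theory on time-periodic functions, with an estimate that is uniform over all harmonics. Conservation of waves compensates for the small divisors. We verify all hypotheses in an explicit example.
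\end{abstract}

\section{Introduction and main results}

\subsection{Motivation}
Spiral waves in reaction-diffusion systems
\begin{equation}\label{rd}
u_t=D\Delta u+f(u;\mu),\qquad x\in\R^2,\quad u\in\R^N,\quad \mu\in\R,
\end{equation}
often meander. Their tip follows a flower-shaped path instead of a circle, and the motion has two frequencies. Barkley \cite{B92,B94} found numerically that meandering sets in through a Hopf bifurcation, and he explained the tip paths by Euclidean symmetry. This picture was developed into a rigorous theory of bifurcation from relative equilibria in \cite{FSSW,GLM,SSW97,SSW99,W}.

The reductions in that theory need a spectral gap. The spirals seen in experiments are Archimedean, that is, they approach a periodic wave train along each ray, and such spirals have no gap \cite{S98,SS23}. Sandstede and Scheel determined their spectra and proved their robustness \cite{SS23}, and they described the Hopf eigenfunctions \cite{SS01}. The lack of a nonlinear Hopf theorem is noted in the introduction of \cite{GS}. To our knowledge none has been proved since. We prove one here.

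\subsection{Our setting}
Let $D$ be a positive diagonal matrix, let $f$ be smooth, and let $(r,\varphi)$ be polar coordinates. We look for solutions $u=U(r,\varphi-\omega t,\sigma t)$, where $U(r,\psi,\tau)$ is $2\pi$-periodic in $\psi$ and $\tau$. From now on $x$ has polar coordinates $(r,\psi)$. With $p=(\omega,\sigma,\mu)$, the equation is
\begin{equation}\label{F}
\mc F(U;p):=TU-D\Delta U-f(U;\mu)=0,\qquad T=\sigma\p_\tau-\omega\p_\psi .
\end{equation}
Rigidly rotating waves are the solutions that do not depend on $\tau$.

There are two obstacles. First, the essential spectrum of an Archimedean spiral is tangent to the imaginary axis at every point of $\ri\omega\Z$. The $m$-th harmonic of $U$ involves the resolvent at $\ri m\sigma$, and $\inf_{m\ge2}\operatorname{dist}(m\sigma,\omega\Z)=0$. Weights that allow exponential growth move the essential spectrum away, but the resulting spaces are not closed under multiplication. Second, a change of $\omega$ changes the wavelength, so the new solutions are in general not uniformly close to the old one.

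\subsection{Summary of contributions}

\paragraph{Fredholm theory with small divisors.}
Hopf bifurcation in the presence of essential spectrum has been established for viscous shocks \cite{SS08,TZ} and for localized oscillations in diffusive media \cite{BKSS,PS}. In these problems the solutions have one frequency, and only the zeroth harmonic meets the essential spectrum. Our starting point is the method of Goh and Scheel \cite{GS} for Cahn--Hilliard fronts. They work directly with time-periodic functions in weighted spaces, obtain Fredholm properties by patching far-field estimates as in \cite{RS}, and use a conservation law to remove the obstruction caused by the neutral mode.

For spirals, conservation of waves replaces conservation of mass. Formally, the phase $\theta$ of the emitted waves solves a viscous Hamilton--Jacobi equation \cite{DSSS}, in which $r$ can serve as time. For a forcing in $L^1(dr)$, the energy estimate bounds $\theta$ in $L^\infty(dr)$ and its derivatives in $L^2(dr)$, whatever the temporal frequency. The nonlinearity is quadratic in these derivatives, so it lies in $L^1(dr)$ again. We prove that this mechanism holds for the full system. The change of variables that exposes it comes from the stability theory of wave trains \cite{DSSS,JZ,dR}.

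\paragraph{Existence of meandering spirals.}
We obtain a branch on which rational and irrational frequency ratios are treated alike. We also obtain local uniqueness, far-field asymptotics, and a formula for the cubic coefficient.

\paragraph{An explicit example.}
We construct a system for which every hypothesis can be checked by hand.

\subsection{Hypotheses}
Let $p_*=(\omega_*,\sigma_*,0)$ with $\omega_*,\sigma_*>0$.

\paragraph{The wave train.}
We assume that the emitted waves are diffusively stable and transport outward.

\begin{Hypothesis}\label{h1}
The equation $k^2Du''+\omega u'+f(u;\mu)=0$ has a nonconstant $2\pi$-periodic solution $u_\infty(\xi)$ at $(k,\omega,\mu)=(k_*,\omega_*,0)$, where $k_*\ne0$. On $L^2(S^1)$, let
\[
\mc B(\nu,\kappa)=D\big((k\p_\xi+\nu)^2-\kappa^2\big)+\omega\p_\xi+f_u(u_\infty;\mu).
\]
For real $(\rho,\kappa)\notin k_*\Z\times\{0\}$, the spectrum of $\mc B(\ri\rho,\kappa)$ lies in the open left half plane. The same holds for $\mc B(0,0)$, apart from an algebraically simple eigenvalue $0$, which continues as
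\[
\Lambda(\nu,\kappa)=-c_g\nu+d_\parallel\nu^2-d_\perp\kappa^2+O(|\nu|^3+|\kappa|^3),\qquad c_g,\,d_\parallel,\,d_\perp>0 .
\]
\end{Hypothesis}

\paragraph{The spiral.}
In expansions for $r\to\infty$, the bound $O(r^{-j})$ also applies to each derivative in $(r,\psi)$.

\begin{Hypothesis}\label{h2}
There is a smooth solution $u_*(x)$ of $\mc F(u_*;p_*)=0$ such that, for some $b_*\in\R$ and some smooth $2\pi$-periodic $u_1$,
\[
u_*=u_\infty(\xi)+r^{-1}u_1(\xi)+O(r^{-2}),\qquad \xi=k_*r+b_*\log r+\psi .
\]
\end{Hypothesis}

This is the form of the far-field expansion derived in \cite{SS23}. The next lemma adjusts the wavelength to $p$.

\begin{Lemma}\label{family}
The quantities $u_\infty,u_1,k,b$ continue smoothly to $p$ near $p_*$. There are smooth functions $u_p(x)$, depending smoothly on $p$, with $u_{p_*}=u_*$ and, uniformly in $p$,
\begin{equation}\label{up}
u_p=u_\infty(\xi)+r^{-1}u_1(\xi)+O(r^{-2}),\qquad \p_pu_p=O(r),\qquad E_p:=\mc F(u_p;p)=O(r^{-2}).
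\end{equation}
Here and below, $\xi=kr+b\log r+\psi$, and $u_\infty,u_1,k,b$ are evaluated at $p$.
\end{Lemma}

\begin{proof}
Let $\Pi$ be the spectral projection of $\mc B(0,0)$ onto its kernel. Then $\Pi(2kDu_\infty'')=-c_gu_\infty'\ne0$. Hence the implicit function theorem, with a phase condition, continues $(u_\infty,k)$ in $(\omega,\mu)$. The function $u^{\rm f}_p=u_\infty(\xi)+r^{-1}u_1(\xi)$ solves \eqref{F} up to $O(r^{-2})$ if and only if
\[
\mc B(0,0)u_1+2kbDu_\infty''+kDu_\infty'=0 .
\]
This holds at $p_*$ by Hypothesis \ref{h2}. Since $c_g\ne0$, the solution $(u_1,b)$ continues smoothly. Fix a smooth $\chi$ with values in $[0,1]$, equal to $0$ for $r\le1$ and to $1$ for $r\ge2$. Set $u_p=u_*+\chi(r)(u^{\rm f}_p-u^{\rm f}_{p_*})$.
\end{proof}

\paragraph{Hopf crossing and non-resonance.}
Let $\la x\ra=(1+|x|^2)^{1/2}$. For $\eta\ge0$, define $L^2_\eta$ by
\[
\|v\|_\eta^2=\int_{\R^2}|v|^2\,\re^{-2\eta\la x\ra}\la x\ra^{-1}dx .
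\]
Positive $\eta$ thus allows growth. For $r\ge1$ the measure is equivalent to $\re^{-2\eta r}dr\,d\psi$. Set
\[
L_p=D\Delta+\omega\p_\psi+f_u(u_p;\mu),\qquad L_*=L_{p_*},\qquad \mc D_\eta=\{v:\ v,\nabla v,\nabla^2v,\p_\psi v\in L^2_\eta\}.
\]

\begin{Hypothesis}\label{h3}
For all small $\eta>0$, the numbers $0$ and $\pm\ri\sigma_*$ are algebraically simple eigenvalues of $L_*:\mc D_\eta\subset L^2_\eta\to L^2_\eta$, and $\ri m\sigma_*$ is not an eigenvalue for any integer $|m|\ge2$.
\end{Hypothesis}

\begin{Remark}
The last condition holds automatically for large $|m|$; see the proof of Proposition \ref{periodic}. Translations produce the eigenvalues $\pm\ri\omega_*$, so the hypothesis excludes $\omega_*\in\sigma_*\Z$, where one expects drift \cite{B94,SSW97}. Other rational ratios are allowed.
\end{Remark}

The eigenfunction at $0$ is $\p_\psi u_*$. Let $q$ be the eigenfunction at $\ri\sigma_*$. By Proposition \ref{main} below, $L_*$ and $\ri\sigma_*-L_*$ are Fredholm of index $0$. So there are functionals $q_0^*$ and $q^*$ that annihilate their ranges, with $\la\p_\psi u_*,q_0^*\ra=\la q,q^*\ra=1$. We can therefore solve
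\begin{equation}\label{aux}
\begin{gathered}
L_*v_\mu+\omega_\mu\p_\psi u_*+f_\mu=0,\qquad L_*v_0+\omega_0\p_\psi u_*+f_{uu}[q,\bar q]=0,\\
(2\ri\sigma_*-L_*)v_2=\tfrac12f_{uu}[q,q]
\end{gathered}
\end{equation}
for $\omega_\mu,\omega_0\in\R$ and $v_\mu,v_0,v_2\in\bigcap_{\eta>0}\mc D_\eta$. Derivatives of $f$ are evaluated at $(u_*;0)$. These functions and $q$ grow subexponentially, so we may define
\begin{align*}
c_1&=\big\la\omega_\mu\p_\psi q+f_{uu}[v_\mu,q]+f_{u\mu}q,\ q^*\big\ra,\\
c_3&=\big\la\omega_0\p_\psi q+f_{uu}[v_0,q]+f_{uu}[v_2,\bar q]+\tfrac12f_{uuu}[q,q,\bar q],\ q^*\big\ra .
\end{align*}
Adding multiples of $\p_\psi u_*$ to $v_\mu$ or $v_0$ has no effect, because $f_{uu}[\p_\psi u_*,q]=(\ri\sigma_*-L_*)\p_\psi q$. The number $c_1$ is the usual expression for the $\mu$-derivative of the Hopf eigenvalue.

\begin{Hypothesis}\label{h4}
$\Re c_1\ne0$.
\end{Hypothesis}

\subsection{Main result}

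\begin{Theorem}\label{T1}
Assume Hypotheses \ref{h1}, \ref{h2}, \ref{h3} and \ref{h4}, and fix an integer $K\ge4$. There are an even $C^K$ function $p(a)$ and bounded classical solutions $U_a$ of $\mc F(U_a;p(a))=0$, defined for small $a\in\R$, with the following properties.
\begin{enumerate}
\item[(i)] \emph{(Expansions)} Locally uniformly in $x$, $U_a$ is $C^K$ in $a$ and $U_a=u_*+2a\Re(q\re^{\ri\tau})+O(a^2)$. With $\mu_2=-\Re c_3/\Re c_1$, and up to errors $O(a^4)$,
\[
\mu=\mu_2a^2,\qquad \sigma=\sigma_*+\Im(c_1\mu_2+c_3)\,a^2,\qquad \omega=\omega_*+(\omega_\mu\mu_2+\omega_0)\,a^2 .
\]
\item[(ii)] \emph{(Far field)} We have $\sup|U_a-u_{p(a)}|\to0$ as $a\to0$. There is a continuous function $\Theta_a$, with periods $2\pi$ and $2\pi\omega/\sigma$, such that the corresponding solution of \eqref{rd} satisfies
\[
\lim_{r\to\infty}\ \sup_{\varphi,t}\big|u-u_\infty\big(kr+b\log r+\varphi-\omega t+\Theta_a(\varphi)\big)\big|=0 .
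\]
In particular, $\Theta_a$ is constant if $\sigma/\omega$ is irrational.
\item[(iii)] \emph{(Uniqueness)} Let $U$ be a classical solution of \eqref{F} for which $|p-p_*|+\sup|U-u_p|$ is sufficiently small. Then either $U$ is independent of $\tau$, or $(U,p)=(U_a,p(a))$ for some $a>0$, up to shifts in $\psi$ and $\tau$.
\end{enumerate}
\end{Theorem}

If the $a^2$-coefficient of $\sigma/\omega$ is nonzero, this ratio is strictly monotone for small $a>0$. Then there is no frequency locking, and the two frequencies are independent for all but countably many $a$.

Section \ref{s2} contains the linear theory, and Section \ref{s3} proves Theorem \ref{T1}. The example is in Section \ref{s4}. Section \ref{s5} lists questions that remain open.

\section{Preliminaries and Fredholm properties}\label{s2}

We first study $z-L_p$ for a single $z$ with $\Re z\ge0$, using only Hypotheses \ref{h1} and \ref{h2}. We then sum over harmonics. Throughout, $p$ is close to $p_*$. Constants do not depend on $p$, $z$ or $\eta$ unless indicated, and we write $\|\cdot\|$ for $\|\cdot\|_\eta$.

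Given $z$, choose $n\in\Z$ and define $\lambda$ and $\kappa$ by
\[
z=\lambda+\ri n\omega,\qquad |\Im\lambda|\le\omega/2,\qquad \kappa=\kappa(r)=n/r .
\]
The small divisor is $\lambda$, and $\kappa$ is a transverse wavenumber. Put
\[
\|v\|_z=\|v\|+\|\nabla v\|+\|\nabla^2v\|+\|(z-\omega\p_\psi)v\| .
\]

\begin{Lemma}\label{reg}
Let $0\le\eta\le1$. If $v$ and the distribution $(z-L_p)v$ belong to $L^2_\eta$, then $v\in\mc D_\eta$ and
\begin{equation}\label{reg1}
\|v\|_z\le C\big(\|(z-L_p)v\|+\|v\|\big).
\end{equation}
There is $z_0>0$ such that $z-L_p$ is invertible for $\Re z\ge z_0$. For $\Re z\le z_0$ and $V=\re^{-\ri n\psi}v$,
\begin{equation}\label{reg2}
\|\p_\psi V\|+\|n\la x\ra^{-1}v\|\le C\|v\|_z .
\end{equation}
\end{Lemma}

\begin{proof}
On the $l$-th angular mode, $z-\omega\p_\psi-D\Delta$ equals $z-\ri\omega l-D\Delta$. The entries of its Fourier symbol at $\zeta\in\R^2$ have modulus at least $c(|z-\ri\omega l|+|\zeta|^2)$. Conjugation with the radial weight preserves the modes and adds terms of order at most one with bounded coefficients, which we absorb by interpolation. Summing over $l$ and adding the bounded term $f_u$ gives \eqref{reg1}. For large $\Re z$, a Neumann series gives invertibility. Finally, \eqref{reg2} follows from
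\[
\omega\p_\psi V=\lambda V-\re^{-\ri n\psi}(z-\omega\p_\psi)v,\qquad \ri nv=\p_\psi v-\re^{\ri n\psi}\p_\psi V,\qquad |\p_\psi v|\le r|\nabla v| . \qedhere
\]
\end{proof}

\subsection{A uniform estimate for one harmonic}
From now on $0\le\Re z\le z_0$. At a fixed radius, let $|V|_0$ and $|V|_{-1}$ be the norms in $L^2(S^1)$ and $H^{-1}(S^1)$. Let $|V|_1=|V|_0+|\p_rV|_0+|\p_\psi V|_0$ and $(V,W)=\int V\cdot W\,d\psi$. Fix an integer $s\ge8$. For a forcing $g$, and for a scalar function $\theta(r)$ supported in $r\ge1$, define
\begin{align*}
[g]_\eta&=\|g\|+\inf_{g=g_1+g_2}\Big(\int_1^\infty\re^{-\eta r}|g_1|_0\,dr+\eta^{-1/2}\|g_2\|\Big),\\
N_\eta(\theta)&=\sup_r\re^{-\eta r}|\theta|+\big\|(\eta^{1/2}+|\lambda|+|\kappa|+r^{-1})\theta\big\|+\sum_{j=1}^{s+2}\|\p_r^j\theta\| .
\end{align*}
For $\eta=0$ we require $g_2=0$. Write $e=\p_ru_p$.

\begin{Proposition}\label{main}
There is $\eta_0>0$ such that the following holds for each sufficiently large $R$ and all $0<\eta\le\eta_0$. Every $v\in\mc D_\eta$ has a decomposition
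\[
v=\theta(r)\re^{\ri n\psi}e+w,\qquad \theta=0\ \text{ for }r\le\max(R,|n|),
\]
which is linear in $v$ and independent of $\eta$, such that, with $g=(z-L_p)v$,
\begin{equation}\label{key}
N_\eta(\theta)+\|w\|_z\le C\big([g]_\eta+\|v\|_{H^1(|x|<2R)}\big).
\end{equation}
The operator $z-L_p:\mc D_\eta\to L^2_\eta$ is Fredholm of index $0$. If $v\in\bigcap_{\eta>0}\mc D_\eta$ and $[g]_0<\infty$, then \eqref{key} also holds for $\eta=0$. In that case $\theta$ has a limit as $r\to\infty$, which is zero unless $\lambda=0$.
\end{Proposition}

The proof needs three lemmas. We have $(z-L_p)(\re^{\ri n\psi}V)=\re^{\ri n\psi}PV$, where for $r\ge1$
\begin{align*}
P&=P^\infty_{\lambda,\kappa(r)}+Q,\\
P^\infty_{\lambda,\kappa}&=\lambda+\kappa^2D-\omega\p_\psi-D(\p_r-br^{-1}\p_\psi)^2-f_u(u_\infty(\xi);\mu),\\
Q&=-L_p-P^\infty_{0,0}-2\ri\kappa r^{-1}D\p_\psi .
\end{align*}
The operator $Q$ is a combination of $1,\p_r,\p_\psi,\p_r\p_\psi,\p_\psi^2$ with coefficients of size $(1+|\kappa|)/r$. Only the coefficient of order zero depends on $\psi$. Hence
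\begin{equation}\label{Q}
|QV|_{-1}\le C(1+|\kappa|)r^{-1}|V|_1 .
\end{equation}
Differentiating the definition of $E_p$ in $r$ gives $L_pe=O(r^{-2})$. For a scalar function $\phi$,
\begin{equation}\label{phase}
(z-L_p)(\phi e)=\big((z-\omega\p_\psi)\phi\big)e-\phi L_pe-D(e\Delta\phi+2\nabla\phi\cdot\nabla e).
\end{equation}
We write $\|G\|_{-1}$ for the norm of $|G|_{-1}$ in $L^2(\re^{-2\eta r}dr)$.

\begin{Lemma}\label{frozen}
Let $V\in\mc D_\eta$ be supported in $r\ge2$.
\begin{enumerate}
\item[(a)] Fix $\delta,M>0$. For small $\eta$, and for constant real $\kappa$ with $|\kappa|\le M$ and $|\lambda|+|\kappa|\ge\delta/2$,
\[
\|V\|\le C_{\delta,M}\|P^\infty_{\lambda,\kappa}V\|_{-1}.
\]
\item[(b)] For small $|\lambda|$ there are $\nu_\lambda\in\C$ and smooth periodic functions $e_\lambda(\xi),a_\lambda(\xi)$, all analytic in $\lambda$, such that $a_0$ annihilates the range of $\mc B(0,0)$ and
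\[
\nu_0=0,\qquad \Re\nu_\lambda\le-c|\lambda|^2\ \text{ for }\Re\lambda\ge0,\qquad e_0=ku_\infty',\qquad (De_0,a_0)=d_\perp/c_g .
\]
Let $G=P^\infty_{\lambda,0}V$, and let $\vartheta'=\nu_\lambda\vartheta+(G,a_\lambda)$ with $\vartheta(1)=0$. Then $\|V-\vartheta e_\lambda\|\le C\|G\|_{-1}$ for all small $\eta>0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
In the coordinates $(r,\xi)$, the operator $\p_r-br^{-1}\p_\psi$ becomes $\p_r+k\p_\xi$. The Laplace transform in $r$ along $\nu=\eta+\ri\rho$ therefore turns $P^\infty_{\lambda,\kappa}$ into $\mc A=\lambda-\mc B(\nu,\kappa)$. By Plancherel's theorem, it suffices to bound the relevant multipliers from $H^{-1}(S^1)$ to $L^2(S^1)$.

On $\re^{\ri j\xi}$, the entries of $\omega\p_\xi+D(k\p_\xi+\nu)^2$ have modulus at least
\[
c\big(|j|+(kj+\rho)^2\big)-C\ \ge\ c'(|j|+|\rho|)-C' .
\]
For large $|\rho|$, the inverse of this operator is thus bounded from $H^{-1}$ to $L^2$, and is $O(1/|\rho|)$ on $L^2$. A Neumann series bounds $\mc A^{-1}$ there.

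Next, $\mc B(\ri jk,0)$ is conjugate to $\mc B(0,0)-\ri j\omega$. So for $p=p_*$, $\eta=0$, $\Re\lambda\ge0$ and $|\Im\lambda|<\omega_*$, Hypothesis \ref{h1} shows that $\mc A:H^1\to H^{-1}$ is invertible unless $\lambda=\kappa=\rho=0$. Compactness gives uniform bounds away from this point, also for small $\eta$ and nearby $p$. This proves (a).

For (b), note that $\Lambda(0,0)=0$ for every $p$, and that $c_g,d_\parallel,d_\perp$ remain real and positive. Near the origin, the only singularity of $\nu\mapsto\mc A^{-1}$ is a simple pole at the root of $\Lambda(\nu,0)=\lambda$,
\[
\nu_\lambda=-\lambda/c_g+d_\parallel\lambda^2/c_g^3+O(\lambda^3).
\]
This expansion gives the bound on $\Re\nu_\lambda$. The residue has rank one, and we write it as $e_\lambda(\cdot,a_\lambda)$. At $\lambda=0$ it equals $\Pi/c_g$, and first-order perturbation theory in $\kappa^2$ gives $\Pi De_0=d_\perp e_0$. The difference
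\[
\mc A^{-1}-(\nu-\nu_\lambda)^{-1}e_\lambda(\cdot,a_\lambda)
\]
is holomorphic near $(\lambda,\nu)=0$. Elsewhere on the line $\Re\nu=\eta$ both terms are bounded. Since $\eta>\Re\nu_\lambda$, the second term is the multiplier of $G\mapsto\vartheta e_\lambda$.
\end{proof}

The next lemma treats the region where the phase is almost neutral.

\begin{Lemma}\label{crit}
There are $\delta\in(0,1)$ and $R_1$ with the following property. Let $|\lambda|\le\delta$, let $\eta>0$ be small, and let $v\in\mc D_\eta$ be supported in $r\ge r_0\ge\max(R_1,|n|/\delta)$. Then $v=\theta\re^{\ri n\psi}e+w$, with $\theta$ supported in $r\ge r_0$, and
\[
N_\eta(\theta)+\|w\|_z\le C[(z-L_p)v]_\eta .
\]
The decomposition is linear and independent of $\eta$. The assertions of Proposition \ref{main} about $\eta=0$ hold for it.
\end{Lemma}

\begin{proof}
Let $V=\re^{-\ri n\psi}v$ and $g=PV$. Take $\vartheta$ from Lemma \ref{frozen}(b), where now
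\[
G=g-\kappa^2DV-QV .
\]
Let $\theta$ be the convolution of $\vartheta$ with a fixed smooth function of integral one supported in $(0,1)$. Both functions vanish for $r\le r_0$, and $|\kappa|\le\delta$ for $r\ge r_0$. Set $W=V-\theta e$, $w=\re^{\ri n\psi}W$, and
\begin{align*}
X&=\sup_r\re^{-\eta r}|\vartheta|+\|(\eta^{1/2}+|\lambda|+|\kappa|)\vartheta\|,\\
H(r)&=|W|_1+|\theta'|+|\theta-\vartheta|+(|\lambda|+|\kappa|+r^{-1})(|\theta|+|\vartheta|).
\end{align*}
Both $X$ and $\|H\|$ are finite because $\eta>0$. Since $r^{-1}\in L^2(1,\infty)$ and all weights are nonincreasing, we have $\|\vartheta/r\|\le CX$ and
\begin{equation}\label{moll}
N_\eta(\theta)+\|\theta-\vartheta\|\le C(X+\|\vartheta'\|).
\end{equation}

\textbf{Step 1: The phase controls the remainder.}
By \eqref{up}, $e_\lambda-e=O(|\lambda|+r^{-1})$. The equation for $\vartheta$, Lemma \ref{frozen}(b) and \eqref{moll} give
\[
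\|\vartheta'\|+\|W\|\le C(X+\|G\|_{-1}).
\]
By \eqref{phase}, $\|(z-L_p)w\|\le\|g\|+CN_\eta(\theta)$. Lemma \ref{reg} therefore yields
\[
N_\eta(\theta)+\|w\|_z+\|H\|\le C(X+\|g\|+\|G\|_{-1}).
\]
On the other hand, \eqref{Q} gives $\|G\|_{-1}\le C\big(\|g\|+X+(\delta+R_1^{-1})\|H\|\big)$. For small $\delta$ and large $R_1$ we conclude that
\begin{equation}\label{slave}
N_\eta(\theta)+\|w\|_z+\|H\|\le C(X+\|g\|),
\end{equation}
with $C$ independent of $\delta$ and $R_1$.

\textbf{Step 2: The phase equation.}
We claim that
\begin{equation}\label{ode}
\vartheta'=\Big(\nu_\lambda-\frac{d_\perp}{c_g}\kappa^2\Big)\vartheta+(g,a_\lambda)+\mc E,\qquad |\mc E|\le C(\kappa^2+r^{-1})H .
\end{equation}
First, $|V-\vartheta e_0|_0+|\lambda\vartheta|\le CH$, so $(DV,a_\lambda)=(d_\perp/c_g)\vartheta+O(H)$. Second, $Q$ is of first order in $\p_r$, so \eqref{Q} gives
\[
(QV,a_\lambda)=\theta\,(Qe,a_0)+O(H/r).
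\]
By \eqref{up}, $e=e_0(\xi)+r^{-1}\tilde e(\xi)+O(r^{-2})$ for a periodic $\tilde e$. Thus $P^\infty_{0,0}e=-r^{-1}\mc B(0,0)\tilde e+O(r^{-2})$, and $a_0$ annihilates the leading term. Together with $L_pe=O(r^{-2})$, this gives
\[
|(Qe,a_0)|\le Cr^{-1}(|\kappa|+r^{-1}).
\]
This proves \eqref{ode}.

\textbf{Step 3: The energy estimate.}
From \eqref{ode},
\[
\tfrac12\big(\re^{-2\eta r}|\vartheta|^2\big)'+c(\eta+|\lambda|^2+\kappa^2)\re^{-2\eta r}|\vartheta|^2\le C\re^{-2\eta r}|\vartheta|\big(|g|_0+\kappa^2H+r^{-1}H\big).
\]
We integrate from $r_0$. The first term on the right contributes at most $CX[g]_\eta$. The second contributes at most $C\delta\|\kappa\vartheta\|\,\|H\|$. The third contributes at most $CR_1^{-1/2}\|H\|\sup\re^{-\eta r}|\vartheta|$. Hence
\[
X\le C[g]_\eta+C(\delta+R_1^{-1/2})\|H\| .
\]
With \eqref{slave}, this proves the estimate for small $\delta$ and large $R_1$.

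If $v\in\bigcap_{\eta>0}\mc D_\eta$ and $[g]_0<\infty$, monotone convergence gives all these bounds for $\eta=0$. Then \eqref{ode} shows that $\vartheta'-\nu_\lambda\vartheta\in L^1(dr)$. So $\vartheta$ converges if $\lambda=0$, and tends to zero otherwise, since then $\Re\nu_\lambda<0$. The same holds for $\theta$.
\end{proof}

We now fix $\delta$ as in Lemma \ref{crit}.

\begin{Lemma}\label{noncrit}
Let $R$ be large and $\eta$ small. If $v\in\mc D_\eta$ is supported where $r\ge R$ and $|\lambda|+|\kappa(r)|\ge\delta/2$, then $\|v\|_z\le C\|(z-L_p)v\|$, with $C$ independent of $R$.
\end{Lemma}

\begin{proof}
Choose radial functions $\chi_j$ with $\sum\chi_j^2=1$, bounded overlap, supports of length at most $\sqrt R$, and $|\chi_j'|+|\chi_j''|\le CR^{-1/2}$. Let $v_j=\chi_jv=\re^{\ri n\psi}V_j$, and let $\kappa_j$ be a value of $\kappa$ on the support of $v_j$.

If $|\kappa_j|>M$, then \eqref{reg2} gives $\|v_j\|\le CM^{-1}\|v_j\|_z$. We fix $M$ so large that this can be absorbed in \eqref{reg1}. If $|\kappa_j|\le M$, then $|\kappa^2-\kappa_j^2|\le CM^2R^{-1/2}$ on the support. Lemma \ref{frozen}(a), \eqref{reg2} and \eqref{Q} then give
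\[
\|v_j\|\le C_{\delta,M}\big(\|PV_j\|+R^{-1/2}\|v_j\|_z\big).
\]
In both cases \eqref{reg1} yields $\|v_j\|_z\le C\|(z-L_p)v_j\|$ for large $R$. Summing the squares, we obtain $\|v\|\le C\|(z-L_p)v\|+CR^{-1/2}\|v\|_z$. One more use of \eqref{reg1} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
Let $\chi_\rho=\chi(r/\rho)$ and $\chi_\infty=0$. Set $r_0=\max(R,|n|/\delta)$ if $|\lambda|\le\delta$, and $r_0=\infty$ otherwise. Split
\[
v=(1-\chi_R)v+(\chi_R-\chi_{r_0})v+\chi_{r_0}v .
\]
Apply Lemmas \ref{reg}, \ref{noncrit} and \ref{crit} to the three pieces, in this order. The third piece defines $\theta$, and we collect everything else in $w$. By the Cauchy--Schwarz inequality, the commutators satisfy
\[
\big[L_p(\chi_\rho v)-\chi_\rho L_pv\big]_\eta\le C\rho^{-1/2}\big\|(|v|+|\nabla v|)\mathbf 1_{\rho\le r\le2\rho}\big\| .
\]
For $\rho=R$ this is bounded by the last term of \eqref{key}. For $\rho=r_0\in(R,\infty)$ we have $\delta/2\le|\kappa|\le\delta$ on the annulus. The right side is then at most $CR^{-1/2}(N_\eta(\theta)+\|w\|_z)$, which we absorb. This proves \eqref{key}. The assertions about $\eta=0$ follow by monotone convergence and from Lemma \ref{crit}.

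For fixed $\eta>0$ and $z$, \eqref{key} implies
\begin{equation}\label{closed}
\|v\|_{\mc D_\eta}\le C_{\eta,n}\big(\|(z-L_p)v\|+\|v\|_{H^1(|x|<2R)}\big).
\end{equation}
The restriction from $\mc D_\eta$ to $H^1(|x|<2R)$ is compact, so $z-L_p$ has closed range and finite-dimensional kernel. The semi-Fredholm index is constant in $z$, and it vanishes at $\Re z=z_0$.
\end{proof}

\subsection{Time-periodic functions}
We now also assume Hypothesis \ref{h3}, and decrease $\eta_0$ so that it holds on $(0,\eta_0]$. Let $\Gamma^\alpha$ denote a product of $|\alpha|$ of the vector fields $\p_{x_1},\p_{x_2},\p_\psi,\p_\tau$. Let $H^j_\eta$ be the space of real functions on $\R^2\times S^1$ with $\Gamma^\alpha V\in L^2(S^1,L^2_\eta)$ for $|\alpha|\le j$. Let $C^j_\eta$ be the space of functions for which $\re^{-\eta\la x\ra}\Gamma^\alpha V$ is bounded and continuous for $|\alpha|\le j$. Set
\[
\mc Y=H^s_0\cap L^1\big((1,\infty),H^s(\mathbb T^2)\big),\qquad (\psi,\tau)\in\mathbb T^2 .
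\]
Sobolev's inequality, in $(x,\tau)$ for $r\le2$ and in $(r,\psi,\tau)$ for $r\ge1$, gives $H^{j+2}_\eta\subset C^j_\eta$. It also shows that elements of $H^2_0$ tend to zero uniformly as $r\to\infty$. Both $H^s_0$ and $H^s(\mathbb T^2)$ are algebras. The Cauchy--Schwarz inequality in $r$ therefore gives
\begin{equation}\label{prod}
\|VW\|_{\mc Y}\le C\|V\|_{H^s_0}\|W\|_{H^s_0}.
\end{equation}

Choose $h_0,h_1\in C_c^\infty$ with $\la h_0,q_0^*\ra=\la h_1,q^*\ra=1$. Choose functionals $\ell_0,\ell_1$, given by integration against $C_c^\infty$ functions, with $\ell_0(\p_\psi u_*)=\ell_1(q)=1$. We take $h_0$ and $\ell_0$ real, and fix $R$ so large that all supports lie in $|x|<R$. For $\beta=(\beta_0,\beta_1)\in\R\times\C$ and $V=\sum V_m(x)\re^{\ri m\tau}$, write
\[
\beta h=\beta_0h_0+2\Re(\beta_1h_1\re^{\ri\tau}),\qquad \ell V=(\ell_0V_0,\ell_1V_1).
\]
We consider the bordered problem
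\begin{equation}\label{border}
(\sigma\p_\tau-L_p)V-\beta h=g,\qquad \ell V=\gamma\in\R\times\C .
\end{equation}

\begin{Proposition}\label{periodic}
The following holds uniformly for $p$ near $p_*$.
\begin{enumerate}
\item[(a)] Let $0<\eta\le\eta_0$, $0\le j\le s$ and $g\in H^j_\eta$. Then \eqref{border} has a unique solution $(V,\beta)$ with $V\in H^0_\eta$, and
\[
\|V\|_{H^j_\eta}+|\beta|\le C_\eta(\|g\|_{H^j_\eta}+|\gamma|).
\]
\item[(b)] If $g\in\mc Y$, then $V=\theta e+w$, where $\theta(r,\psi,\tau)$ is real, vanishes for $r\le R$, and is linear in $(g,\gamma)$. The vector
\[
\zeta=(w,\nabla w,\nabla^2w,\ \theta/r,\nabla\theta,\nabla^2\theta,T\theta)
\]
satisfies
\begin{equation}\label{zeta}
\|\zeta\|_{H^s_0}+\sup_r\|\theta(r,\cdot)\|_{H^s(\mathbb T^2)}+|\beta|\le C(\|g\|_{\mc Y}+|\gamma|).
\end{equation}
As $r\to\infty$, $\theta$ converges in $H^s(\mathbb T^2)$ to a function $\theta_\infty$ with $T\theta_\infty=0$.
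\end{enumerate}
\end{Proposition}

\begin{proof}
We solve for the harmonics $V_m$ with $m\ge0$ and obtain the others by conjugation. We use Proposition \ref{main} with $z=\ri m\sigma=\lambda_m+\ri n_m\omega$, and denote the decomposition by $(\theta_m,w_m)$. For $m=0$ we take its real part.

\textbf{Step 1: Large $m$.}
If $|n_m|\ge2R$, then $V_m=w_m$ on $|x|<2R$. By \eqref{reg2} and interpolation,
\[
\|V_m\|_{H^1(|x|<2R)}\le C_R|n_m|^{-1/2}\|w_m\|_z .
\]
So the local term in \eqref{key} can be absorbed for $m\ge m_0$. The operator $\ri m\sigma-L_p$ is then injective, and hence invertible.

\textbf{Step 2: The remaining harmonics.}
Fix $m<m_0$. If $m\ge2$, omit $\beta_m$ and $\gamma_m$ below. We claim that solutions $V_m\in\mc D_{\eta_0}$ satisfy
\begin{equation}\label{local}
\|V_m\|_{H^1(|x|<2R)}+|\beta_m|\le C(\|g_m\|_{\eta_0}+|\gamma_m|).
\end{equation}
Otherwise there is a sequence $p\to p_*$ along which the left side equals one and the data tend to zero. By \eqref{closed}, a subsequence converges weakly in $\mc D_{\eta_0}$ and strongly in $H^1(|x|<2R)$. Since $u_p\to u_*$ locally uniformly, the limit is a nonzero solution of the homogeneous problem at $p_*$. For $m\ge2$ this contradicts Hypothesis \ref{h3}. For $m=0,1$, pairing with $q_0^*$ or $q^*$ gives $\beta_m=0$. Then $\ell_mV_m=0$ gives $V_m=0$, again a contradiction.

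By \eqref{local} and \eqref{closed}, the problem for the $m$-th harmonic is injective for every $\eta\in(0,\eta_0]$. It has index zero, so it is invertible. Since $\|g_m\|_{\eta_0}\le\|g_m\|_\eta$, both steps together give, for all $m$,
\begin{equation}\label{modes}
N_\eta(\theta_m)+\|w_m\|_{\ri m\sigma}+|\beta_m|\le C([g_m]_\eta+|\gamma_m|).
\end{equation}
If $[g_m]_0<\infty$, the solutions for different $\eta$ agree by uniqueness, so \eqref{modes} also holds for $\eta=0$.

\textbf{Step 3: Higher derivatives.}
Let $0\le\eta\le\eta_0$. Suppose that $(\sigma\p_\tau-L_p)W\in H^j_\eta$ and that $\p_\tau^iW\in H^0_\eta$ for $i\le j$. We claim that $W,\nabla W,\nabla^2W,TW\in H^j_\eta$, with the corresponding bound.

Assume inductively that $W\in H^i_\eta$ with $i\le j$. The vector fields commute with $\Delta$, their commutators with $T$ lie in their span, and all $\Gamma^\alpha u_p$ are bounded. Hence $(\sigma\p_\tau-L_p)\Gamma^\alpha W\in H^0_\eta$ for $|\alpha|\le i$. Lemma \ref{reg}, applied to each harmonic, gives $\nabla W,\nabla^2W,TW\in H^i_\eta$. If $i<j$, the identity $\omega\p_\psi=\sigma\p_\tau-T$ and the bound on $\p_\tau^{i+1}W$ give $W\in H^{i+1}_\eta$. This proves the claim.

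\textbf{Step 4: Summation.}
By \eqref{modes}, $\|V_m\|_\eta\le C_\eta(\|g_m\|_\eta+|\gamma_m|)$. With Step 3, this proves (a).

For (b), let $\theta=\sum\theta_m(r)\re^{\ri(n_m\psi+m\tau)}$. Minkowski's inequality gives
\[
\sum_m\la m\ra^{2s}[g_m]_0^2\le C\|g\|_{\mc Y}^2 .
\]
On the $m$-th term of $\theta$, the operator $T$ acts as $\lambda_m$, and $\p_\psi,\p_\tau$ give factors $O(\la m\ra)$. Since $|n_m|\le r$ on the support, a Cartesian derivative of order $j\ge1$ of this term is bounded by
\[
C\Big(\frac{1+|n_m|}{r}|\theta_m|+\sum_{i=1}^j|\p_r^i\theta_m|\Big).
\]
Thus \eqref{modes} with $\eta=0$ bounds $\beta$ and all terms of \eqref{zeta} that involve $\theta$. It also bounds $\p_\tau^iw$ in $H^0_0$ for $i\le s$. By \eqref{phase}, $(\sigma\p_\tau-L_p)w$ is bounded in $H^s_0$, and Step 3 completes \eqref{zeta}. The limit $\theta_\infty$ exists by dominated convergence in $m$. It contains only terms with $\lambda_m=0$, so $T\theta_\infty=0$.
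\end{proof}

\section{Proof of main theorem}\label{s3}

We use a Lyapunov--Schmidt reduction in bordered form. For $\bp=(p,a)\in\R^3\times\C$ near $\bp_*=(p_*,0)$, we solve
\begin{equation}\label{G}
\mc G(U,\beta;\bp):=\big(\mc F(U;p)-\beta h,\ \ell(U-u_*)-(0,a)\big)=0 .
\end{equation}
We then show that the solution depends smoothly on $\bp$, and finally solve $\beta=0$.

\subsection{The auxiliary equation}

\begin{Lemma}\label{exist}
For $\bp$ near $\bp_*$, equation \eqref{G} has a solution $(U(\bp),\beta(\bp))$ of the form
\begin{equation}\label{ansatz}
U(r-\theta,\psi,\tau)=u_p(r,\psi)+w(r,\psi,\tau),
\end{equation}
with $(\theta,w)$ as in Proposition \ref{periodic}(b). Moreover, $\|U(\bp)-u_p\|_{C^{s-2}_0}\to0$ as $\bp\to\bp_*$.
\end{Lemma}

\begin{proof}
Given a small $g\in\mc Y$, solve \eqref{border} with $\gamma=(\ell_0(u_*-u_p),a)$. By \eqref{zeta}, $\theta$ is small in $C^{s-2}_0$. So $\Phi(r,\psi,\tau)=(r-\theta,\psi,\tau)$ is a diffeomorphism, equal to the identity for $r\le R$. Define $U$ by \eqref{ansatz}. Then the second equation in \eqref{G} holds.

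Under composition with $\Phi$, the operators $\p_r$, $r^{-1}\p_\psi$, $T$ and the coefficient $r^{-1}$ become
\[
\tilde\p=\frac{\p_r}{1-\theta_r},\qquad \frac{r^{-1}\p_\psi+r^{-1}\theta_\psi\tilde\p}{1-\theta/r},\qquad T+(T\theta)\tilde\p,\qquad \frac{r^{-1}}{1-\theta/r}.
\]
The undifferentiated phase enters only through $\theta/r$. Consequently $\mc F(U;p)\circ\Phi-Tw$ is a smooth pointwise function of $x$ and $\zeta$. For small $\zeta$, all its derivatives with respect to $\zeta$ and the vector fields are bounded. To first order, $U=u_p+w+\theta e$. Taylor expansion in $\zeta$ therefore gives
\[
\mc F(U;p)\circ\Phi=E_p+(\sigma\p_\tau-L_p)(w+\theta e)-\theta\p_rE_p+\mc N(x,\zeta),
\]
where $\mc N(x,0)=0$ and $\p_\zeta\mc N(x,0)=0$. Since $(\beta h)\circ\Phi=\beta h$, equation \eqref{G} holds if
\begin{equation}\label{fix}
g=-E_p+(\theta/r)\,r\p_rE_p-\mc N(x,\zeta).
\end{equation}

For small $\zeta$ we have $\|\p_\zeta\mc N(\cdot,\zeta)\|_{H^s_0}\le C\|\zeta\|_{H^s_0}$. Indeed, in each term of the chain rule, estimate the factor of highest order in $L^2$ and the others in $L^\infty$. The mean value formula and \eqref{prod} then give
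\[
\|\mc N(\cdot,\zeta)-\mc N(\cdot,\zeta')\|_{\mc Y}\le C\big(\|\zeta\|_{H^s_0}+\|\zeta'\|_{H^s_0}\big)\|\zeta-\zeta'\|_{H^s_0}.
\]
By \eqref{up}, $E_{p_*}=0$ and dominated convergence, $\|E_p\|_{\mc Y}+\|r\p_rE_p\|_{H^s_0}\to0$ as $p\to p_*$. Using \eqref{prod} and \eqref{zeta}, we see that the right side of \eqref{fix} is a contraction on a small ball in $\mc Y$. Its fixed point satisfies $\|g\|_{\mc Y}\le C(\|E_p\|_{\mc Y}+|\gamma|)$. Hence $\theta$ and $w$ tend to zero in $C^{s-2}_0$ as $\bp\to\bp_*$, and so does $U-u_p$.
\end{proof}

\subsection{Dependence on parameters}
The integers $n_m$ jump as $p$ varies, so $\theta$ and $w$ need not be continuous in $\bp$. We recover smoothness of $U$ in spaces that allow growth, as is done for center manifolds in \cite{VvG}. Let $J$ be a large integer depending only on $K$. Take $s=2J+8$ and $\eta_1=2^{-J}\eta_0$, and set
\[
\mc Z_i=C^{s-5-2i}_{2^i\eta_1},\qquad 0\le i\le J .
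\]

\begin{Lemma}\label{smooth}
For $\bp$ near $\bp_*$, $(U(\bp),\beta(\bp))$ is the only classical solution of \eqref{G} for which $\sup|U-u_p|$ is below a fixed small constant. It is a $C^{K+1}$ function of $\bp$ with values in $\mc Z_i\times\R\times\C$, for some $i\le J/2$.
\end{Lemma}

\begin{proof}
Let $\mc M(\bp)$ be the linearization of $\mc G$ in $(U,\beta)$ at $U=U(\bp)$. It differs from the operator in \eqref{border} by multiplication with a function that is small in $C^{s-2}_0$. By Proposition \ref{periodic}(a) and a Neumann series, $\mc M(\bp)^{-1}$ exists and is uniformly bounded on $H^j_\eta$, for $j\le s-2$ and the finitely many weights $\eta=2^i\eta_1$.

Let $(U',\beta')$ solve \eqref{G} at $\bp'$, and let $V=U'-U$. Then
\begin{equation}\label{diff}
\mc M(\bp)(V,\beta'-\beta)=\big(\mc R+\mc F(U';p)-\mc F(U';p'),\ (0,a'-a)\big),
\end{equation}
where $\mc R=f(U';\mu)-f(U;\mu)-f_u(U;\mu)V$. If $\bp'=\bp$, this gives
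\[
\|V\|_{H^0_{\eta_0}}+|\beta'-\beta|\le C\sup|V|\,\|V\|_{H^0_{\eta_0}},
\]
which proves uniqueness.

Now let $U'=U(\bp')$ and $S=\sum_{|\alpha|\le s-3}|\Gamma^\alpha V|$. The function $S$ is uniformly bounded. By Lemma \ref{exist} and \eqref{up}, $S\le\epsilon+C\la x\ra|\bp'-\bp|$, where $\epsilon$ is as small as we wish near $\bp_*$. Hence, for $|\alpha|\le s-3$,
\[
|\Gamma^\alpha\mc R|\le CS^2\le C\epsilon S+C\la x\ra|\bp'-\bp| .
\]
The other terms on the right of \eqref{diff} are $O(|\bp'-\bp|)$ in $C^{s-3}_0$. Absorbing the term $C\epsilon S$, we find that $\beta$ is Lipschitz and that $U$ is Lipschitz into $H^{s-3}_{\eta_1}\subset\mc Z_0$.

Products of two functions, the vector fields, and $\mc M(\bp)^{-1}$ all map $\mc Z_i$ boundedly into $\mc Z_{i+1}$. For the inverse, this follows from $C^j_\eta\subset H^j_{2\eta}\subset C^{j-2}_{2\eta}$. The right side of \eqref{diff} thus equals $-\p_\bp\mc G\cdot(\bp'-\bp)+O(|\bp'-\bp|^2)$ in $\mc Z_1$. So the solution is differentiable in $\mc Z_2$, with
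\begin{equation}\label{der}
\p_\bp(U,\beta)=-\mc M(\bp)^{-1}\p_\bp\mc G(U,\beta;\bp).
\end{equation}

Suppose that $U$ is $C^j$ into some $\mc Z_i$, where $j\ge0$. Since $U$ is uniformly bounded, Taylor's formula shows that $f_u(U;\mu)$ and $\p_\bp\mc G$ are $C^j$ into a later space of the scale. Hence $\mc M(\bp)$ is $C^j$ as an operator from each space into a later one. The identity
\[
\mc M(\bp')^{-1}-\mc M(\bp)^{-1}=-\mc M(\bp')^{-1}\big(\mc M(\bp')-\mc M(\bp)\big)\mc M(\bp)^{-1},
\]
applied repeatedly, gives the same for the inverse. By \eqref{der}, $(U,\beta)$ is $C^{j+1}$ into a later space. The number of spaces used in this step depends only on $j$. So the induction reaches $K+1$ within the first half of the scale if $J$ is large.
\end{proof}

\subsection{The reduced equation}
By uniqueness, replacing $a$ with $a\re^{\ri\phi}$ shifts $U$ by $\phi$ in $\tau$, preserves $\beta_0$, and multiplies $\beta_1$ by $\re^{\ri\phi}$. In particular, for $a=0$ the solution is independent of $\tau$ and $\sigma$. We now take $a$ real. Then $\beta_0$ is even in $a$ and $\beta_1$ is odd.

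Differentiate \eqref{G} in $\omega$ at $\bp_*$ and pair the zeroth harmonic with $q_0^*$. This gives $\p_\omega\beta_0=-1$. We may therefore solve $\beta_0=0$ for $\omega=\Omega(\sigma,\mu,a)$. After this substitution,
\[
\beta_1=a\,B(\sigma,\mu,a),
\]
where $B$ is $C^K$ and even in $a$.

Lemma \ref{smooth} allows us to expand \eqref{G} in Taylor series. At $a=0$, the $\mu$-derivative gives the first equation of \eqref{aux}, so $\p_\mu\Omega=\omega_\mu$. At $(\sigma,\mu)=(\sigma_*,0)$, the orders $a$ and $a^2$ give $B(\sigma_*,0,0)=0$, $\Omega=\omega_*+\omega_0a^2+O(a^4)$ and
\[
U=u_*+2a\Re(q\re^{\ri\tau})+a^2\big(v_0+2\Re(v_2\re^{2\ri\tau})\big)+O(a^3).
\]
At the orders $a(\sigma-\sigma_*)$, $a\mu$ and $a^3$, we pair the first harmonic with $q^*$. The unknown Taylor coefficients of $U$ drop out, and we obtain
\[
B=\ri(\sigma-\sigma_*)-c_1\mu-c_3a^2+O\big((|\sigma-\sigma_*|+|\mu|+a^2)^2\big).
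\]
Since $\Re c_1\ne0$, the implicit function theorem solves $B=0$ for $(\sigma,\mu)$ as even $C^K$ functions of $a$. With $U_a=U(p(a),a)$, this proves (i).

The first claim in (ii) is part of Lemma \ref{exist}. As $r\to\infty$ we have $w\to0$ and $\theta\to\theta_\infty$ uniformly. So \eqref{ansatz} and \eqref{up} give $U_a-u_\infty(\xi+k\theta_\infty)\to0$ uniformly. Because $T\theta_\infty=0$,
\[
\theta_\infty(\varphi-\omega t,\sigma t)=\theta_\infty(\varphi,0).
\]
Set $\Theta_a=k\theta_\infty(\cdot,0)$. Taking $t=2\pi/\sigma$ shows that it has period $2\pi\omega/\sigma$.

For (iii), recall that $\ell_0(\p_\psi u_*)=1$. By the intermediate value theorem, a small shift in $\psi$ achieves $\ell_0(U_0-u_*)=0$, where $U_0$ here denotes the zeroth harmonic. A shift in $\tau$ makes $a=\ell_1U_1$ real and nonnegative. Since $\p_\psi u_p$ is bounded, $\sup|U-u_p|$ is still small. Lemma \ref{smooth} gives $U=U(p,a)$ and $\beta(p,a)=0$. Hence $a=0$ or $B=0$. This completes the proof of Theorem \ref{T1}. \qed

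\section{An oscillator in the core: an explicit example}\label{s4}

We prescribe a spiral, read off a $\lambda$--$\omega$ system that it solves, and couple this system to an oscillator that becomes unstable in the core.

\subsection{The system}
Let $\eps>0$ be small and $y=\la x\ra^{-1}$. Define
\[
I=1-\eps^3y-(1-\eps^3)y^2,\qquad v=\eps ry(\eps+y),\qquad A_*=\sqrt I\,\exp\Big(\ri\psi+\ri\int_0^rv\Big).
\]
The function $A_*$ is smooth on $\R^2$. Using $y'=-ry^3$ and $r^2y^2=1-y^2$, we compute
\begin{align*}
\mathsf g&:=r^{-2}-\Delta\sqrt I/\sqrt I+v^2=y^2+3y^4+\eps^2(1-y^2)(\eps+y)^2+\eps^3y^3\tilde{\mathsf g},\\
\mathsf m&:=(rIv)'/(rI)=\eps^2y+3\eps^2y^3+4\eps y^4+\eps^4y^2\tilde{\mathsf m},\\
\mathsf V&:=-\re^{\la x\ra}\Delta\re^{-\la x\ra}=y+y^2+y^3-1,
\end{align*}
where $\tilde{\mathsf g},\tilde{\mathsf m}$ are smooth in $(y,\eps)\in[0,1]\times[0,\frac12]$. The map $y\mapsto I$ is a diffeomorphism of $[0,1]$. We regard $\mathsf g,\mathsf m,\mathsf V$ as smooth functions of $I$ and extend them smoothly to $\R$. For $(A,Z)\in\C^2\cong\R^4$, consider
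\begin{equation}\label{ex}
\begin{aligned}
A_t&=\Delta A+\big(\mathsf g(|A|^2)-\ri\,\mathsf m(|A|^2)-\ri\omega_*\big)A+Z,\\
Z_t&=\Delta Z+\big(\mu+\ri\sigma_*+\mathsf V(|A|^2)+\gamma|Z|^2\big)Z,\qquad\gamma\in\R .
\end{aligned}
\end{equation}

\begin{Theorem}\label{T2}
Fix a small $\eps>0$. Choose $\omega_*>0$ outside a countable set, and then $\sigma_*>0$ outside a countable set. Then $u_*=(A_*,0)$ satisfies all hypotheses of Theorem \ref{T1}. Both signs of $\mu_2$ occur as $\gamma$ varies.
\end{Theorem}

\subsection{The zero eigenvalue}
Let $L^A$ be the linearization of the first equation with respect to $A$, in the rotating frame.

\begin{Lemma}\label{radial}
Let $\eps$, and then $\eta$, be small. Suppose that $A_*(\alpha+\ri\phi)\in\mc D_\eta$, with $\alpha,\phi$ real and radial, and that $L^A\big(A_*(\alpha+\ri\phi)\big)=c\,\ri A_*$ with $c\in\R$. Then $c=0$, $\alpha=0$, and $\phi$ is constant.
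\end{Lemma}

\begin{proof}
Put $\varpi=rI$, $B=-\alpha$ and $j=\phi'+2v\alpha$. The real and imaginary parts of the equation become
\begin{equation}\label{rad}
-\varpi^{-1}(\varpi B')'+PB=2vj,\qquad (\varpi j)'=\varpi(c+GB),
\end{equation}
where $P=-2I\mathsf g_I-4v^2$ and $G=-2(I\mathsf m)_I$. The functions $B'$ and $j$ are $O(r)$ at the origin, and $B,j$ are $O(\re^{\eta r})$ at infinity. We have
\[
\mathsf g_y=2\eps^3+2y+12y^3+O(\eps^2y),\qquad -I_y=\eps^3+2(1-\eps^3)y,\qquad |(I\mathsf m)_y|\le C\eps(\eps+y).
\]
Hence, with $C$ independent of $\eps$,
\[
\tfrac32I\le P\le C,\qquad 0\le v\le C\eps(\eps+y)\sqrt I,\qquad (\eps+y)|G|\le C .
\]
For $y\le\frac12$ we also have $y\mathsf m_y\ge(1-C\eps^2)\mathsf m$ and $I-y|I_y|\ge\frac14-C\eps^3$. So $G\ge G_0(\eps)>0$ for $r\ge\sqrt3$.

Let $Y_0\ge1$ be smooth, with $Y_0=1$ on $[0,1]$ and $Y_0(t)=t$ for $t\ge2$. Set $Y=Y_0(dr)$ and $\Psi=(\eps+1/Y)\re^Y$. For a small constant $d>0$ that is independent of $\eps$,
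\[
-\varpi^{-1}(\varpi\Psi')'+P\Psi\ge\tfrac12I\Psi ,
\]
and $\Psi$ is comparable to $(\eps+y)\re^{dr}$. Take $\eta<d$ and let $\|j\|_d=\sup|j|I^{-1/2}\re^{-dr}$. The maximum principle, with barrier $\Psi$, bounds the positive and negative parts of $B$ by $B_\pm\le C\eps\|j_\pm\|_d\Psi$. Therefore
\[
|G|B_\pm\le C\eps\|j_\pm\|_d\,\re^{dr}.
\]
Since $\varpi$ is increasing, integration of the second equation in \eqref{rad} gives $\|j\|_d\le C(|c|+\eps\|j\|_d)$. So $\|j\|_d\le C|c|$, which settles the case $c=0$.

Otherwise, scale so that $c=1$. Then $1+GB>0$ for $r\le\sqrt3$, and $1+GB\ge-GB_-$ for $r\ge\sqrt3$. Integrating again gives $\|j_-\|_d\le C\eps\|j_-\|_d$. Thus $j\ge0$ and $B\ge0$, and $F=\varpi j$ is positive and increasing. Multiply the first equation in \eqref{rad} by $\varpi$, and test it with a translate of a fixed bump function supported in $[r,r+1]$, where $r\ge2$. Since $v\ge\eps^2/2$ there,
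\[
F(r)\le C_\eps\int_r^{r+1}\varpi B\le C_\eps'\big(F(r+1)-F(r)\big).
\]
So $F$ grows at least at an exponential rate that is independent of $\eta$. This is impossible for small $\eta$.
\end{proof}

\subsection{Verification of the hypotheses}

\begin{proof}[Proof of Theorem \ref{T2}]
Hypothesis \ref{h2} holds by construction, with $k_*=\eps^2$ and $b_*=\eps$. At $I=1$ we have $\mathsf g_I=-2$, $\mathsf m_I=-1/\eps$ and $\mathsf V=-1$. The linearization at the wave train is triangular, and its $Z$-block has spectrum with real part at most $-1$. In amplitude and phase variables the $A$-block has constant coefficients. Its Bloch eigenvalues are $\Lambda_\pm(\rho+lk_*,\kappa)+\ri l\omega_*$, $l\in\Z$, where
\[
\Lambda_\pm(\rho,\kappa)=-\rho^2-\kappa^2-2\pm2\sqrt{1+\eps^4\rho^2-\ri\eps\rho}.
\]
Bounding the root by its modulus gives $\Re\Lambda_+\le-(1-\eps^2)\rho^2-\kappa^2$. Also $\Re\Lambda_-\le-2$. So Hypothesis \ref{h1} holds, with $c_g=\eps$.

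The operator $L^A$ commutes with the circle action generated by $\mc J=\p_\psi-\ri$, where $\ri$ acts as a rotation of $\R^2$. Moreover, $L^A(\omega_*)=L^A(1)+(\omega_*-1)\mc J$. By Proposition \ref{main} and the analytic Fredholm theorem, the imaginary eigenvalues of $L^A(1)$ lie in one countable set $\Sigma$ for all small $\eta$. Choose $\omega_*$ so that $\ri l(\omega_*-1)\notin\Sigma$ for all integers $l\ne0$. Decomposing into eigenspaces of $\mc J$ shows that the generalized kernel of $L^A$ lies in $\ker\mc J$. By Lemma \ref{radial}, the eigenvalue $0$ is algebraically simple. Next, choose $\sigma_*$ so that no $\ri m\sigma_*$ with $m\ne0$ is an eigenvalue of $L^A$. Each choice excludes a countable set.

The complexified $Z$-block of $L_*$ consists of the two operators $\Delta+\mathsf V+\omega_*\p_\psi\pm\ri\sigma_*$. We treat each angular mode separately. Since $\mathsf V\to-1$, generalized eigenfunctions in $L^2_\eta$ for imaginary eigenvalues decay exponentially. The self-adjoint operator $\Delta+\mathsf V$ has the positive, and hence simple, ground state $Z_0=\re^{-\la x\ra}$ with eigenvalue $0$. So the only imaginary eigenvalues of this block are $\pm\ri\sigma_*$, and they are algebraically simple. Since $L_*$ is triangular, Hypothesis \ref{h3} follows.

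The spiral does not depend on $\mu$, and $q^*$ acts only on the $Z$-component. Hence $c_1=1$. Normalize $q$ so that $Z=aZ_0\re^{\ri\tau}+O(a^2)$. Then $c_3$ equals $\gamma\int Z_0^4/\int Z_0^2$ plus a term independent of $\gamma$. This proves the last claim.
\end{proof}

\section{Discussion}\label{s5}

Theorem \ref{T1} reduces the existence of meandering Archimedean spirals to spectral information about the rigid spiral and its wave train. For models of excitable media such information is available numerically \cite{B92,SS23}, and we have not verified it analytically. Our proof also requires that all species diffuse.

Two further questions remain. We have not proved that supercritical branches are stable. Nor do we treat the drift resonances $\omega_*\in\sigma_*\Z$. A drifting spiral emits waves whose wavenumber depends on the direction, so the family $u_p$ would lose its rotational structure. One would then need a version of Proposition \ref{main} in which different values of $n$ are coupled.

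\end{document}
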